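# Ellipticity does not restore pathwise uniqueness for the stochastic heat equation: the sharp logarithmic threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_tu=\partial_x^2u+\sigma(u)\dot W$ with space-time white noise, on the circle or the line. We give an explicit coefficient with $\frac12\le\sigma\le\frac32$, Hölder of every order below $3/4$, for which pathwise uniqueness fails from every bounded continuous initial condition. We also locate the threshold on the logarithmic scale. Pathwise uniqueness holds for all bounded $\sigma$ with modulus $r^{3/4}\log^A(1/r)$ if and only if $A\le1/4$, whether or not ellipticity is assumed.

## 1. Introduction

Let $D$ be $\mathbb T=\mathbb R/\mathbb Z$ or $\mathbb R$, and let $\sigma$ and $u_0$ be bounded and continuous. A *solution* of

$$\partial_tu=\partial_x^2u+\sigma(u)\dot W\tag{1}$$

is a continuous adapted random field, on a filtered probability space carrying an $(\mathcal F_t)$-white noise $W$, such that

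$$u_t(x)=P_tu_0(x)+\int_0^t\!\!\int_D p_{t-s}(x-y)\,\sigma(u_s(y))\,W(ds,dy).$$

Here $P_t$ is the heat semigroup and $p_t$ is its kernel. *Pathwise uniqueness* means that two solutions with the same $u_0$, filtration and noise coincide. A solution is *strong* if it is adapted to the filtration of $W$.

### Known results

* Mytnik and Perkins [MP] proved pathwise uniqueness on $\mathbb R$ for $\gamma$-Hölder $\sigma$ with $\gamma>3/4$. Li, Xiong and Yang [LXY] recently reached $\gamma=3/4$.
* Mueller, Mytnik and Perkins [MMP] proved nonuniqueness for $\sigma(u)=|u|^\gamma$, $\gamma<3/4$, and $u_0=0$. The case $\gamma<1/2$ is in [BMP]. For $\sigma(u)=\sqrt u$, pathwise nonuniqueness among nonnegative solutions is proved in [Ch] with immigration, and in the recent preprint [SBM] without it. All these coefficients vanish at a point.
* For bounded $\sigma$ that is bounded away from zero, Han proved uniqueness in law on $\mathbb T$, first for $\gamma>2/3$ [H1] and then for every $\gamma>0$ [H2].

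Ellipticity therefore removes the $3/4$ barrier for uniqueness in law. Does it also lower the barrier for pathwise uniqueness? For one-dimensional SDEs, Barlow [Ba] showed that it does not lower the Yamada–Watanabe exponent $1/2$ [YW]. For (1), to my knowledge, no elliptic counterexample was known at any Hölder exponent.

### New results

Put $\rho_A(r)=r^{3/4}\log^A(e+1/r)$, with $\rho_A(0)=0$. Define

$$\sigma_A(y)=1+\kappa\sum_{j\ge1}c_j\cos(2^jy),\qquad c_j=j^A2^{-3j/4},$$

where $\kappa>0$ is any number with $\kappa\sum c_j\le\frac12$. Then $\frac12\le\sigma_A\le\frac32$. By Lemma 5 below, $\sigma_A$ has modulus of continuity $C\rho_A$.

**Theorem 1.** Let $A>1/4$, and let $T=4^{-n_0}$, where $n_0$ is any integer that is sufficiently large in terms of $A$ and $\kappa$.

(a) Let $\sigma=\sigma_A$. For every bounded continuous $u_0$ there are two solutions $u,v$ of (1), starting from $u_0$ and with the same filtration and noise, such that

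$$\mathbb E\int_0^1|u_T(x)-v_T(x)|\,dx\ge T/24.$$

(b) The same holds for $\sigma(y)=1\wedge\rho_A(|y|)$ and $u_0=0$, with $u\equiv0$. In this case uniqueness in law also fails.

**Corollary 2.** Let $D=\mathbb T$, $A>1/4$ and $\sigma=\sigma_A$. For every continuous $u_0$, equation (1) has no strong solution on any time interval $[0,T]$ with $T>0$.

This corollary uses the theorem of [H2]. No other proof below depends on a recent preprint.

**Theorem 3.** Let $\rho:(0,\infty)\to(0,\infty)$ be such that $\rho(r)/r^{1/2}$ is nondecreasing, $\rho(r)/r^{3/4}$ is nonincreasing, and

$$\int_0^1\frac{r^2}{\rho(r)^4}\,dr=\infty.\tag{2}$$

Set $\rho(0)=0$. If $\sigma$ is bounded and $|\sigma(y)-\sigma(y')|\le\rho(|y-y'|)$, then pathwise uniqueness holds for (1).

For $0\le A\le1/4$ we have $r\rho_A'/\rho_A\in[\frac12,\frac34]$, and $C\rho_A$ satisfies (2). The two theorems therefore give:

**Corollary 4.** Let $A\ge0$. Pathwise uniqueness holds for every bounded $\sigma$ with modulus $O(\rho_A)$ if and only if $A\le1/4$. The same is true within the class $\frac12\le\sigma\le\frac32$.

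Necessity of (2) is proved here only on the scale $\rho_A$, not for general moduli.

### Ideas and credit

The strategy for Theorem 1 has parallels with the work of Hess-Childs and Rowan [HR] on additive SDEs. They derive nonuniqueness from a cascade of separation estimates. At each scale, many mean-zero hits from sinusoids with random phases accumulate at the central-limit rate. The failures are summable over scales, and compactness turns a vanishing perturbation into a second solution.

Here the sinusoids are the terms of $\sigma_A$, and the solution itself supplies their random phases. On the length scale $q=2^{-n}$, the hits sustain a difference of height $h\approx\rho_A(h)q^{1/2}$, and hence of mass about $q^3n^{4A}$.

One small perturbation is not enough, because its expected mass cannot grow. As in [MMP], we therefore plant many seeds of alternating sign. If mass is injected at unit rate, a $q^2\times q$ space-time box produces about $n^{-4A}$ clusters of scale $q$. This is summable exactly when $A>1/4$.

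We confine each cluster to a deterministic region, delete the clusters that grow too slowly or collide, and pay for all deletions by $L^1$ contraction. This needs only an averaged lower bound on the increments of $\sigma$. That is essential, since the increments of $\sigma_A$ have no pointwise lower bound.

Using a coefficient that is rough everywhere goes back to [Ba]. Short-time Gaussian approximation is a familiar device; see [FP, H2]. The proof of Theorem 3 is separate. It replaces the Yamada–Watanabe test functions by a Moreau envelope of the $L^1$ norm in $H^{-1}$.

## 2. The coefficient and the lattice equation

In Sections 2–5, $A>1/4$ and we are in case (a) or (b) of Theorem 1. Constants $c,C$ may depend on $A$ and $\kappa$.

**Lemma 5.** The function $\sigma_A$ has modulus $C\rho_A$. There are $c,K>0$ such that, if $|z|\le\frac12$ and $\xi$ is Gaussian with any mean and standard deviation at least $K|z|$, then

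$$\mathbb E|\sigma_A(\xi+z)-\sigma_A(\xi)|^2\ge c\,\rho_A(|z|)^2.$$

*Proof.* For $0<|z|\le\frac12$, choose $j\ge1$ with $1\le2^j|z|<2$. Then $c_j\asymp\rho_A(|z|)$ and

$$\sum_kc_k\min(2,2^k|z|)\le Cc_j.$$

Together with boundedness, this gives the modulus. Next expand

$$\mathbb E\big[(\sigma_A(\xi+z)-\sigma_A(\xi))e^{-i2^j\xi}\big]=\frac\kappa2\sum_{k,\pm}c_k(e^{\pm i2^kz}-1)\,\mathbb Ee^{i(\pm2^k-2^j)\xi}.$$

The term with frequency $+2^j$ has modulus at least $\kappa c_j\sin\frac12$. In every other term $|\pm2^k-2^j|\ge2^{j-1}$, so these terms total at most $C\kappa c_je^{-K^2/8}$. Take $K$ large and apply Cauchy–Schwarz. ∎

In both cases (a) and (b), $\sigma$ is bounded and

$$|\sigma(y)-\sigma(y')|\le C_\gamma|y-y'|^\gamma\qquad\text{for every }\gamma\in(0,\tfrac34).\tag{3}$$

### The lattice

For a large integer $N$, put $\delta=16^{-N}$ and $\mathbb G=\delta\mathbb Z/\Lambda\mathbb Z$. Here $\Lambda=1$ if $D=\mathbb T$. If $D=\mathbb R$, take $\Lambda=2N$ and identify $\mathbb G$ with $\delta\mathbb Z\cap[-N,N)$.

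On the lattice, $\int f$ means $\delta\sum_xf(x)$. The size $|I|$ of a set and the norms $\|f\|_p$ refer to this measure. The symbols $\Delta,P_t,p_t$ denote the discrete Laplacian, its semigroup and its kernel:

$$p_t(x)=\frac1\Lambda\sum_ke^{-t\omega(k)+ikx},\qquad\omega(k)=4\delta^{-2}\sin^2(k\delta/2)\asymp k^2,\tag{4}$$

where $k\in\frac{2\pi}\Lambda\mathbb Z\cap(-\frac\pi\delta,\frac\pi\delta]$. Uniformly in $N$, this gives

$$\|p_t\|_\infty+\|p_t\|_2^2\le Ct^{-1/2}\quad(0<t\le1),\qquad\|p_t\|_2^2\ge ct^{-1/2}\quad(\delta^2\le t\le1).\tag{5}$$

For $I\subset\mathbb G$, let $P^I_t$ be the semigroup killed outside $I$. Its kernel lies between $0$ and $p_t$.

Let $B_t(x)=\delta^{-1}W([0,t]\times[x,x+\delta))$, and let $u$ solve

$$du=\Delta u\,dt+\sigma(u)\,dB.\tag{6}$$

In case (b) we always take $u\equiv0$.

### Clusters

A *cluster* with sign $\iota\in\{\pm1\}$ on an interval $I\subset\mathbb G$ is a process $z$ that vanishes off $I$, starts nonnegative, and satisfies on $I$

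$$dz=\Delta z\,dt+a\,dB,\qquad a=\iota\big(\sigma(u+\iota z)-\sigma(u)\big).\tag{7}$$

We use the following standard fact [RY, Lemma IX.3.3].

**(T)** If a continuous semimartingale $Y$ satisfies $d\langle Y\rangle\le C|Y|\,dt$, then the local times of $Y$ and $-Y$ at $0$ vanish. Hence $d|Y|=\operatorname{sgn}(Y)\,dY$, with $\operatorname{sgn}0=0$.

Combine (T) with (3) for $\gamma=\frac12$ and with $\int\operatorname{sgn}(f)\Delta f\le0$. This gives pathwise uniqueness for (6), and then for (7). The same argument applied to the negative part gives $z\ge0$.

The finite system (6)–(7) has continuous coefficients of linear growth. By the Yamada–Watanabe theorem it has a unique strong solution, and this solution is Markov.

On all of $\mathbb G$ we have $dz=(\Delta z-\beta)\,dt+a\,dB$, where $\beta=1_{I^c}\Delta z\ge0$ is the leakage. Thus the *mass* $M_t=\int z_t$ is a continuous nonnegative supermartingale, and

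$$d\langle M\rangle_t=Q_t\,dt,\qquad Q_t=\int a_t^2\le CM_t.$$

## 3. The one-scale estimate

Fix $0<\varepsilon<\min\{1,(4A-1)/5\}$. For $n\ge1$ and $q=2^{-n}$, set

$$\ell_n=qn^\varepsilon,\qquad\lambda_n=q^3n^{1+2\varepsilon},\qquad\mu_n=q^{25/8},\qquad k_n=\lceil n^\varepsilon\rceil.$$

The next estimate says that little expected mass is carried by paths whose mass never exceeds $\lambda_n$.

**Proposition 6.** There is $n_1$ such that the following holds for $n_1\le n\le N$. For any cluster on an interval with $|I|\le3\ell_n$, and any deterministic initial values of $(u,z)$, with $u=0$ in case (b),

$$\mathbb E\Big[M_{q^2};\ \sup_{t\le q^2}M_t\le\lambda_n\Big]\le2^{-k_n}M_0+8\mu_n.$$

*Proof.* Drop the subscript $n$ and put $\tau=q^2/k$. It suffices to prove

$$M_0\le\lambda\quad\Longrightarrow\quad\mathbb E[M_\tau\wedge\lambda]\le\tfrac12M_0+4\mu.\tag{8}$$

Indeed, let $e_j=\mathbb E[M_{j\tau};\,M_{i\tau}\le\lambda\text{ for all }i\le j]$. The Markov property and (8) give $e_{j+1}\le e_j/2+4\mu$, so $e_k\le2^{-k}M_0+8\mu$.

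In this proof, $\|\cdot\|$ is the $L^2(\Omega)$ norm. We write $X\preceq q^\alpha$ if $X\le C_\eta q^{\alpha-\eta}$ for every $\eta>0$. All constants are independent of $n,N,I$ and the initial values.

**Step 1: size of the cluster.** Let $Y=\sup_{t\le\tau,\,x}t\|z_t(x)\|^2$, which is finite. The mild form of (7), with (3) and (5), gives

$$\|z_t(x)\|^2\le\frac{C\lambda^2}t+C_\gamma\int_0^t(t-s)^{-1/2}(Y/s)^\gamma\,ds.$$

Hence $Y\le C\lambda^2+C_\gamma\tau^{3/2-\gamma}Y^\gamma$, and so

$$Y\le C\lambda^2+C_\gamma\tau^{(3/2-\gamma)/(1-\gamma)}.$$

The last exponent tends to $3$ as $\gamma\uparrow\frac34$, so $Y\preceq q^6$. For $t\in[\tau/4,\tau]$ it follows that

$$\|z_t(x)\|\preceq q^2,\qquad\|a_t(x)\|\preceq q^{3/2},\qquad\mathbb EQ_t\preceq q^4,\qquad\|Q_t\|\le C\|M_t\|\preceq q^3.\tag{9}$$

**Step 2: averaging over the phase.** Fix $t\in[\tau/2,\tau]$, and put $r=q^6$ and $t'=t-r$. For large $n$ we have $t'\ge\tau/4$ and $r\ge2\delta^2$. Define

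$$\bar u_s=P_{s-t'}u_{t'},\qquad\tilde u=\bar u_t+\int_{t'}^tP_{t-s}\big(\sigma(\bar u_s)\,dB_s\big),$$

$$\tilde z=P^I_rz_{t'},\qquad\tilde M=\int\tilde z,\qquad\tilde a=\iota\big(\sigma(\tilde u+\iota\tilde z)-\sigma(\tilde u)\big).$$

We have $\|u_s(x)-\bar u_s(x)\|\le Cr^{1/4}$ for $s\in[t',t]$. Itô's isometry, (3), (5) and (9) then give

$$\|u_t(x)-\tilde u(x)\|\preceq q^{21/8},\qquad\|z_t(x)-\tilde z(x)\|\preceq q^3,\qquad\|a_t(x)-\tilde a(x)\|^2\preceq q^{63/16}.\tag{10}$$

Also $M_t-\tilde M=\int_{t'}^t\int(P^I_{t-s}1)\,a_s\,dB_s$, so

$$\|M_t-\tilde M\|\preceq(q^6q^4)^{1/2}=q^5.\tag{11}$$

Condition on $\mathcal F_{t'}$. Then $\tilde z$ is deterministic. In case (a), $\tilde u(x)$ is Gaussian, with standard deviation at least $cq^{3/2}$ by (5) and $\sigma\ge\frac12$. Lemma 5 gives a constant $c_*>0$ such that

$$\mathbb E[\tilde a(x)^2\mid\mathcal F_{t'}]\ge cn^{2A}\tilde z(x)^{3/2}\qquad\text{when }\tilde z(x)\le c_*q^{3/2}.$$

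In case (b) this holds directly, because $\tilde u=0$. For all values of $\tilde z$ we therefore have

$$\mathbb E[\tilde a^2\mid\mathcal F_{t'}]\ge cn^{2A}\big(\tilde z^{3/2}-c_*^{-1/2}q^{-3/4}\tilde z^2\big).$$

Since $\tilde z=\mathbb E[z_t\mid\mathcal F_{t'}]$, we have $\mathbb E\tilde z(x)^2\preceq q^4$. Now use $a_t^2\ge\frac12\tilde a^2-(a_t-\tilde a)^2$ and (10), integrate over $I$, and apply Jensen's inequality $\int\tilde z^{3/2}\ge|I|^{-1/2}\tilde M^{3/2}$. The result is

$$\mathbb E[Q_t\mid\mathcal F_{t'}]\ge b\tilde M^{3/2}-\mathcal E,\qquad b=cn^{2A}\ell^{-1/2},\qquad\mathcal E\ge0,\quad\mathbb E\mathcal E\preceq q^{17/4}.\tag{12}$$

**Step 3: accumulating the hits.** Let

$$g(y)=\min\{\mu^{-1/2},\,y^{-1/2},\,\lambda y^{-3/2}\}.$$

This function is $2\mu^{-3/2}$-Lipschitz, and it satisfies

$$\int_0^\infty g\le4\sqrt\lambda,\qquad g(y)y^{3/2}\ge y\wedge\lambda-\mu.$$

Multiply (12) by $g(\tilde M)$, take expectations, and replace $\tilde M$ by $M_t$. This gives

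$$\frac{\mathbb E[g(M_t)Q_t]}b\ge\mathbb E[M_t\wedge\lambda]-\mu-\|M_t-\tilde M\|-\frac{\mathbb E\mathcal E}{b\mu^{1/2}}-\frac{2\|M_t-\tilde M\|\,\|Q_t\|}{b\mu^{3/2}}.$$

By (9), (11) and (12), the last three terms are $\preceq q^5$, $\preceq q^{51/16}$ and $\preceq q^{61/16}$ respectively. Each is at most $\mu=q^{50/16}$ for large $n$. Since $M\wedge\lambda$ is a supermartingale,

$$\mathbb E[g(M_t)Q_t]\ge b\big(\mathbb E[M_\tau\wedge\lambda]-4\mu\big),\qquad t\in[\tau/2,\tau].\tag{13}$$

The function $f(y)=\int_0^\infty(y\wedge w)g(w)\,dw$ is nonnegative and increasing. It satisfies $f''=-g$ and $f(y)\le4\sqrt\lambda\,y$. Itô's formula for the supermartingale $M$ gives

$$\tfrac12\,\mathbb E\int_0^\tau g(M_t)Q_t\,dt\le f(M_0)\le4\sqrt\lambda\,M_0.$$

Combining this with (13),

$$\mathbb E[M_\tau\wedge\lambda]\le\frac{16\sqrt\lambda}{b\tau}M_0+4\mu\le Cn^{\frac12+\frac52\varepsilon-2A}M_0+4\mu.$$

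The exponent of $n$ is negative by the choice of $\varepsilon$. This proves (8) for large $n$. ∎

## 4. The cascade

Fix a large $n_0\ge\max(n_1,3)$, so that $\ell_n<\frac16$ for $n\ge n_0$. For such $n$ we have $\frac12\ell_n\le\ell_{n+1}\le\frac23\ell_n$. Put $T=4^{-n_0}$ and let $N>n_0$.

### Construction

**Seeds.** Let $(t_i,x_i)$ enumerate, in order of nondecreasing time, all pairs with

$$t_i\in4^{-N}\mathbb Z\cap[0,T),\qquad x_i\in\big\{\tfrac14+3\ell_Nj:\ 0\le j<\lfloor1/(6\ell_N)\rfloor\big\}.$$

We call the elements of $4^{-N}\mathbb Z\cap[0,T)$ *grid times*. Seed $i$ has sign $\iota_i=(-1)^{4^Nt_i}$ and mass $m=4^{-N}\ell_N$. The total mass of the seeds is

$$\sum_im=T\ell_N\lfloor1/(6\ell_N)\rfloor\ge T/12.\tag{14}$$

For $n_0\le n\le N+1$, let $I_i^n=\{x\in\mathbb G:|x-x_i|\le\ell_n\}$. This set lies in $(0,1)$, and $\ell_n\le|I^n_i|\le3\ell_n$. Let $\psi_i$ be the multiple of $1_{I_i^{N+1}}$ with integral $m$.

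Let $v$ solve (6) with the same initial condition and noise as $u$, except that $\iota_i\psi_i$ is added to $v$ at time $t_i$, for each $i$.

**Proposition 7.** If $n_0$ is large enough, then for every $N>n_0$,

$$\mathbb E\int_{\mathbb G\cap(0,1)}|v_T-u_T|\ge T/24.$$

We prove this by comparing $v-u$ with a signed sum of clusters that have disjoint supports.

**Stages.** Put $\theta_{N+1}=0$ and $\theta_n=\theta_{n+1}+4^{-n}$, so that $4^{-n}\le\theta_n\le\frac43\,4^{-n}$. Cluster $i$ is in *stage* $n$ when $t-t_i\in[\theta_{n+1},\theta_n)$, and its *scheduled interval* is then $I_i^n$.

The stages occur in the order $N,N-1,\dots$, and only stages $n\ge n_0$ occur before time $T$. The schedule is deterministic and changes only at grid times.

**Dynamics.** Between grid times, each living cluster $z_i$ follows (7), with sign $\iota_i$, on its scheduled interval. Unborn and killed clusters are zero. At each grid time we perform three operations in order.

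1. *Test.* A living cluster that has just completed stage $n$ is killed, unless its mass exceeded $\lambda_n$ at some time during that stage.
2. *Birth.* The seeds of this time start clusters $z_i=\psi_i$.
3. *Exclusion.* Among the clusters now alive, simultaneously kill every $i$ whose scheduled interval meets that of a living cluster $j<i$.

Let $M_i$ be the mass of cluster $i$. Let $L_i(t)$ be the total mass it has lost by time $t$, through leakage or killing. Set $\bar M_i=m$ before $t_i$, and $\bar M_i=M_i+L_i$ from $t_i$ on. Then

$$\bar M_i(t)=m+\int_0^t\!\!\int a_i\,dB$$

is a continuous, nonnegative, square-integrable martingale.

Between grid times, living clusters occupy disjoint intervals. Hence $\langle\bar M_i,\bar M_j\rangle=0$ for $i\ne j$. Stopping $\bar M_j$ when it first reaches $[\lambda,\infty)$ gives, for deterministic $t\le T$, $\lambda>0$ and $i\ne j$,

$$\mathbb P\Big(\sup_{s\le t}\bar M_j(s)>\lambda\Big)\le\frac m\lambda,\qquad\mathbb E\Big[\bar M_i(t);\ \sup_{s\le t}\bar M_j(s)>\lambda\Big]\le\frac{m^2}\lambda.\tag{15}$$

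### The losses are summable

**Lemma 8.** If $n_0$ is large enough, then $\mathbb EL_i(T)\le m/4$ for every $i$ and every $N>n_0$.

*Proof.* There are three kinds of loss. For the first two, condition on the start of stage $n$ and compare with the solution of (7) continued through the whole stage without killing. The expected mass at the start of any stage is at most $m$.

*Leakage.* At the start of stage $n$ the cluster is supported in $I_i^{n+1}$. Let $X$ be the random walk on $\delta\mathbb Z$ with generator $\Delta$, started at $0$, and let $q=2^{-n}$. The mean of (7) evolves by the killed semigroup. So the expected fraction of mass that leaks during the stage is at most $\mathbb P(\sup_{t\le q^2}|X_t|\ge\ell_n/3)$. Now

$$\mathbb Ee^{\pm X_{q^2}/q}=\exp\big(2q^2\delta^{-2}(\cosh(\delta/q)-1)\big)\le e^2.$$

By Doob's inequality, the expected leakage in stage $n$ is at most $2e^2e^{-n^\varepsilon/3}m$.

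*Tests.* The probability that cluster $i$ starts stage $n$ alive is at most $8^{n+1}m$. For $n<N$ this follows from (15), since the cluster passed the test at level $\lambda_{n+1}\ge8^{-n-1}$. For $n=N$ it follows from $8^Nm\ge1$. By Proposition 6, the expected mass removed by the test after stage $n$ is at most

$$2^{-k_n}m+8\mu_n8^{n+1}m=\big(2^{-k_n}+64\cdot2^{-n/8}\big)m.$$

*Exclusion.* For $j<i$, let $T_{ij}$ be the first grid time in $[t_i,T)$ at which the two scheduled intervals meet. Ignore $j$ if there is no such time. Let $n(i,j)$ be the stage of $j$ at time $T_{ij}$. Both quantities are deterministic.

Cluster $j$ can exclude $i$ only at time $T_{ij}$. Indeed, if both were alive at a later time, both were alive just before the exclusion step at $T_{ij}$, and $i$ would have been killed then.

Moreover $n(i,j)<N$. Otherwise both clusters were born at $T_{ij}$, and their intervals are disjoint because distinct sites are at least $3\ell_N$ apart.

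So if $j$ excludes $i$ and $n=n(i,j)$, then $j$ has passed the test at level $\lambda_{n+1}$. The mass removed is at most $\bar M_i(T_{ij})$. By (15), the expected loss caused by $j$ is at most $m^2/\lambda_{n+1}$.

If $n(i,j)=n$, then $0\le t_i-t_j<\theta_n$. Also $|x_i-x_j|\le2\ell_n$, since $i$ is no older than $j$. For fixed $i$ and $n$, the number of such $j$ is at most

$$4^N\theta_n\cdot\frac{3\ell_n}{\ell_N}\le\frac{4\cdot4^{-n}\ell_n}m.$$

Together they contribute at most $4m\,4^{-n}\ell_n/\lambda_{n+1}\le32\,n^{-1-\varepsilon}m$.

Adding the three kinds of loss,

$$\mathbb EL_i(T)\le m\sum_{n\ge n_0}\Big(2e^2e^{-n^\varepsilon/3}+2^{-n^\varepsilon}+64\cdot2^{-n/8}+32\,n^{-1-\varepsilon}\Big).$$

The series converges, so its tail is at most $\frac14$ for large $n_0$. ∎

*Proof of Proposition 7.* Put $Z=\sum_i\iota_iz_i$. Since the supports are disjoint,

$$\sigma(u)+\sum_i\iota_ia_i=\sigma(u+Z).$$

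Between grid times, $w=v-u-Z$ therefore satisfies

$$dw=\Big(\Delta w+\sum_i\iota_i\beta_i\Big)dt+\big(\sigma(v)-\sigma(v-w)\big)\,dB,$$

where $\beta_i$ is the leakage of cluster $i$. Initially $w=0$. Births do not change $w$, and killing cluster $i$ adds $\iota_iz_i$ to it. By (T) and $\int\operatorname{sgn}(w)\Delta w\le0$,

$$\mathbb E\|w_T\|_1\le\sum_i\mathbb EL_i(T).$$

On the other hand, $Z_T$ is supported in $(0,1)$, and

$$\mathbb E\|Z_T\|_1=\sum_i\mathbb EM_i(T)=\sum_i\big(m-\mathbb EL_i(T)\big).$$

Lemma 8 and (14) now give

$$\mathbb E\int_{\mathbb G\cap(0,1)}|v_T-u_T|\ge\sum_i\big(m-2\,\mathbb EL_i(T)\big)\ge T/24.\qquad∎$$

## 5. Proofs of Theorem 1 and Corollary 2

Keep $n_0$ fixed. Write $u^N,v^N$ for the processes above, started from $u_0|_{\mathbb G}$ and run for all $t\ge0$.

**The perturbation vanishes.** Let $\Psi$ be the sum of the $\psi_i$ born at one grid time. It is the same for every grid time, and $\|\Psi\|_2\le m/\ell_{N+1}\le2\cdot4^{-N}$. Put

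$$F^N_t=\sum_{t_i\le t}\iota_iP_{t-t_i}\psi_i.$$

This is obtained from $\Psi$ by the Fourier multiplier $\sum_j(-1)^je^{-(t-j4^{-N})\omega(k)}$, summed over grid times $j4^{-N}\le t$. The sum is alternating, with monotone terms of size at most $1$, so its modulus is at most $1$. Hence

$$\sup_t\|F^N_t\|_2\le2\cdot4^{-N}.\tag{16}$$

The process $\hat v^N=v^N-F^N$ is continuous, starts from $u_0$, and solves

$$d\hat v^N=\Delta\hat v^N\,dt+\sigma(\hat v^N+F^N)\,dB.$$

**Tightness.** This is the usual argument for lattice approximations; compare [Gy]. Each of $u^N$ and $\hat v^N$ equals $P_tu_0$ plus a stochastic convolution $S^N$ with uniformly bounded integrand. The first term converges locally uniformly to the continuum heat flow, by Donsker's theorem.

Set $p_t=0$ for $t<0$. By (4) and Parseval's identity, on bounded time intervals,

$$\int_0^\infty\|p_{t-s}(x-\cdot)-p_{t'-s}(x'-\cdot)\|_2^2\,ds\le C\big(|t-t'|^{1/2}+|x-x'|\big).$$

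The Burkholder–Davis–Gundy inequality gives, for every $p\ge2$ and uniformly in $N$,

$$\mathbb E|S^N_t(x)-S^N_{t'}(x')|^p\le C_p\big(|t-t'|^{1/4}+|x-x'|^{1/2}\big)^p.$$

Interpolate linearly in $x$, and regard $W$ as a Brownian sheet. By Kolmogorov's criterion, $(u^N,\hat v^N,W)$ is tight for locally uniform convergence. Let $(u,v,W)$ be a subsequential limit in law.

**Identification of the limit.** Future increments of $W$ are independent of the past of the triple for each $N$, and hence also in the limit. So $W$ is a white noise for the filtration generated by $(u,v,W)$.

Let $\phi,\psi\in C_c^\infty(D)$, and test the equation for $\hat v^N$ against $\phi$. The discrete Laplacian of $\phi$ converges uniformly to $\phi''$. By (16) and (3), $F^N$ disappears from the brackets in the limit. The moment bounds give uniform integrability. It follows that

$$\mathcal M_t=\langle v_t-u_0,\phi\rangle-\int_0^t\langle v_s,\phi''\rangle\,ds$$

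is a martingale with bracket $\int_0^t\!\int\sigma(v)^2\phi^2$, and that its covariation with $W(\psi)$ is $\int_0^t\!\int\sigma(v)\phi\psi$. Thus $\mathcal M-\iint\sigma(v)\phi\,dW$ has zero bracket and vanishes.

So $v$ solves the weak form of (1), and the same argument applies to $u$. On $\mathbb R$, the moment bounds also give continuous paths in the space of continuous functions of subexponential growth. The weak and mild forms are equivalent in this class [Sh, Theorem 2.1]. On $\mathbb T$, the equivalence follows by testing against Fourier modes.

Finally, Proposition 7, (16) and uniform integrability give $\mathbb E\int_0^1|u_T-v_T|\ge T/24$. In case (b), $u^N\equiv0$ and so $u\equiv0$. This proves Theorem 1. ∎

*Proof of Corollary 2.* We use [H2, Theorem 1.1]: if $\sigma$ is globally Hölder of some positive order and $0<c\le|\sigma|\le C$, then for each $u_0\in L^2(\mathbb T)$ the law of a mild solution on $C([0,T];L^2(\mathbb T))$ is unique.

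Since $\sigma_A\ge\frac12$, the noise is recovered from $u$ by integrating $1/\sigma_A(u)$ against the martingale measure $du-\partial_x^2u\,dt$. Hence the joint law of $(u,W)$ is unique too.

If one solution on $[0,T]$ had the form $u=\Theta(W)$ with $\Theta$ measurable, every solution would therefore satisfy the same identity. This would give pathwise uniqueness on $[0,T]$, contradicting Theorem 1 with $4^{-n_0}\le T$. ∎

## 6. Proof of Theorem 3

We now work in the continuum. Let $u,v$ be two solutions with the same initial condition and noise. Put $z=u-v$ and $a=\sigma(u)-\sigma(v)$. Then $a$ is bounded and $|a|\le\rho(|z|)$.

Let $\chi=1$ on $\mathbb T$, and $\chi(x)=1/\cosh x$ on $\mathbb R$. In both cases $|\chi'|,|\chi''|\le\chi\le1$.

### A regularized $L^1$ norm

For $h>0$ set

$$\ell=\frac{h^2}{4\rho(h)^2},\qquad\mathcal K=h(1-\ell^2\partial_x^2),\qquad\|f\|_*^2=\langle f,\mathcal K^{-1}f\rangle.$$

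Since $\ell=O(h^{1/2})$ as $h\to0$, there is $h_0$ such that $\ell\le\frac12$ for $h\le h_0$. For such $h$, the kernel of $\mathcal K^{-1}$ is at most $\coth(1/(2\ell))/(2h\ell)\le1/(h\ell)$. Thus

$$\|f\|_*^2\le(h\ell)^{-1}\|f\|_1^2.\tag{17}$$

For $f\in L^1\cap L^2$, define

$$\Phi_h(f)=\inf_{w\in L^1\cap L^2}\Big\{\|w\|_1+\tfrac12\|f-w\|_*^2\Big\}.$$

This functional is nonnegative, vanishes at $0$, and is $1$-Lipschitz for the $L^1$ norm. For $\psi\in C_c^\infty$ with $|\psi|\le1$, Cauchy–Schwarz gives $\Phi_h(f)\ge\langle f,\psi\rangle-\frac12\langle\psi,\mathcal K\psi\rangle$. Hence

$$\liminf_{h\to0}\Phi_h(f)\ge\|f\|_1.\tag{18}$$

**Lemma 9.** Let $h\le h_0$. Each $f\in L^1\cap L^2$ has a unique decomposition

$$f=\mathcal K\phi+w,\qquad\phi\in H^2,\quad|\phi|\le1,\quad w\phi=|w|.$$

The pair $(\phi,w)$ depends measurably on $f$. With $S=\{|w|\le h\}$, the following hold.

(i) For $k\in L^1\cap L^3$,

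$$\Phi_h(f+k)\le\Phi_h(f)+\langle\phi,k\rangle+\tfrac12\|1_Sk\|_*^2+2h^{-2}\|k\|_3^3.$$

(ii) If $f=\chi\zeta\in H^2$, then

$$\langle\phi,\chi\zeta''\rangle\le3\|f\|_1-\frac1{2h\ell^2}\int_S(|f|-2h)_+^2.$$

*Proof.* We use the classical penalization of an obstacle problem. Let $\phi_j\in H^1$ minimize

$$\tfrac12\langle\phi,\mathcal K\phi\rangle+\tfrac j2\int(|\phi|-1)_+^2-\langle f,\phi\rangle.$$

Then $\mathcal K\phi_j+w_j=f$, where $w_j=j\operatorname{sgn}(\phi_j)(|\phi_j|-1)_+$. In particular $\phi_j\in H^2$. Integration by parts gives $\langle\mathcal K\phi_j,w_j\rangle\ge0$, so

$$\|\mathcal K\phi_j\|_2^2+\|w_j\|_2^2\le\|f\|_2^2.$$

Along a subsequence, $\phi_j\to\phi$ weakly in $H^2$ and locally uniformly, and $w_j\to w$ weakly in $L^2$. In the limit $|\phi|\le1$, with $w\le0$ on $\{\phi<1\}$ and $w\ge0$ on $\{\phi>-1\}$. Thus $w\phi=|w|$. The set $\{|\phi|=1\}$ has finite measure, so $w\in L^1$.

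Decompositions of $f$ and $\tilde f$ satisfy $\langle\phi-\tilde\phi,w-\tilde w\rangle\ge0$. Therefore

$$\langle\phi-\tilde\phi,\mathcal K(\phi-\tilde\phi)\rangle\le\langle\phi-\tilde\phi,f-\tilde f\rangle.$$

This gives uniqueness and the continuity of $f\mapsto\phi$ from $L^2$ to $H^1$. Measurability follows.

The function $w$ attains the infimum in $\Phi_h(f)$. Indeed, for any competitor $\hat w$, add the two inequalities

$$\|\hat w\|_1\ge\|w\|_1+\langle\phi,\hat w-w\rangle,\qquad\tfrac12\|f-\hat w\|_*^2\ge\tfrac12\|f-w\|_*^2-\langle\phi,\hat w-w\rangle.$$

(i) Use the competitor $w+1_{S^c}k$ for $f+k$. On $S^c$ we have $\phi=\operatorname{sgn}w$ and

$$|w+k|\le|w|+\phi k+2|k|1_{\{|k|>h\}}.$$

The quadratic term equals $\frac12\|f-w\|_*^2+\langle\phi,1_Sk\rangle+\frac12\|1_Sk\|_*^2$. Adding the two contributions proves (i).

(ii) Almost everywhere on $\{|\phi|=1\}$, and hence on $\{w\ne0\}$, we have $\phi'=\phi''=0$. It follows that

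$$\langle\phi'',f\rangle=-h\|\phi'\|_2^2-h\ell^2\|\phi''\|_2^2,$$

$$2\int|\phi'||f|=2h\int|\phi'|\,|\phi-\ell^2\phi''|\le h\|\phi'\|_2^2+2h\|\phi\|_2^2+2h\ell^4\|\phi''\|_2^2.$$

Also $h\|\phi\|_2^2\le\langle\phi,\mathcal K\phi\rangle=\langle\phi,f\rangle-\|w\|_1\le\|f\|_1$. Since $\chi\zeta''=f''-2(\chi'\zeta)'+\chi''\zeta$ and $\ell\le\frac12$,

$$\langle\phi,\chi\zeta''\rangle\le\langle\phi'',f\rangle+2\int|\phi'||f|+\|f\|_1\le3\|f\|_1-\tfrac12h\ell^2\|\phi''\|_2^2.$$

Finally, $h\ell^2|\phi''|=|f-w-h\phi|\ge|f|-2h$ on $S$. ∎

### An Itô inequality

Define

$$V_h(s,x)=\frac1{2h\ell^2}\Big[\ell\chi^2\rho(|z_s|)^2-(\chi|z_s|-2h)_+^2\Big]_+(x).$$

**Lemma 10.** For $h\le h_0$ and $t_*>0$,

$$\mathbb E\Phi_h(\chi z_{t_*})\le3\int_0^{t_*}\mathbb E\|\chi z_s\|_1\,ds+\mathbb E\int_0^{t_*}\!\!\int V_h\,dx\,ds.$$

*Proof.* The field $z$ is a stochastic convolution with bounded integrand. On $[0,t_*]\times D$ it has bounded moments of every order, and it is uniformly continuous into $L^2(\Omega)$. The same holds for $\rho(|z|)$, since $\rho$ is increasing and subadditive, with $\rho(r)\le C(r^{1/2}+r^{3/4})$.

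For $\eta>0$ put $\zeta=P_\eta z$. The field $\zeta$ and its spatial derivatives have the same properties, with constants depending on $\eta$.

Partition $[0,t_*]$ into intervals $[t,t+\tau]$. The increment of $\chi\zeta$ over one interval is $k=k_1+k_2$, where

$$k_1=\chi\int_t^{t+\tau}\zeta_s''\,ds,\qquad k_2=\chi\int_t^{t+\tau}\!\!\int p_\eta(\cdot-y)a_s(y)\,W(ds,dy).$$

Apply Lemma 9 to $f=\chi\zeta_t$. The resulting $\phi$ and $S$ are $\mathcal F_t$-measurable, so $\mathbb E\langle\phi,k_2\rangle=0$. For fixed $h$ and $\eta$, and uniformly in $t$,

$$\mathbb E\langle\phi,k_1\rangle=\tau\,\mathbb E\langle\phi,\chi\zeta_t''\rangle+o(\tau),\qquad\mathbb E\|k\|_3^3=O(\tau^{3/2}),$$

$$\mathbb E\|k_1\|_1^2=O(\tau^2),\qquad\mathbb E\|k_2\|_1^2=O(\tau).$$

By (17), $\mathbb E\|1_Sk\|_*^2=\mathbb E\|1_Sk_2\|_*^2+O(\tau^{3/2})$. Itô's isometry for the Hilbert norm $\|\cdot\|_*$, followed by (17) and Jensen's inequality, gives

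$$\mathbb E\|1_Sk_2\|_*^2=\mathbb E\int_t^{t+\tau}\!\!\int a_s(y)^2\,\|1_S\chi\,p_\eta(\cdot-y)\|_*^2\,dy\,ds\le\frac1{h\ell}\,\mathbb E\int_t^{t+\tau}\!\!\int_S\chi^2P_\eta(a_s^2)\,dx\,ds.$$

By Lemma 9(i) and (ii), the increment of $\mathbb E\Phi_h(\chi\zeta)$ is therefore at most

$$3\tau\,\mathbb E\|\chi\zeta_t\|_1+\frac1{2h\ell^2}\,\mathbb E\int_t^{t+\tau}\!\!\int\Big[\ell\chi^2P_\eta\big(\rho(|z_s|)^2\big)-(\chi|\zeta_t|-2h)_+^2\Big]_+dx\,ds+o(\tau).$$

This bound no longer involves $\phi$ or $S$. Sum over the partition, let $\tau\to0$, and then let $\eta\to0$. The uniform $L^2(\Omega)$ continuity noted above, the integrability of $\chi$, and the Lipschitz property of $\Phi_h$ justify both limits. ∎

### Averaging over $h$

Write $y=\chi|z_s|$ at a given point. Since $\rho(r)/r^{3/4}$ is nonincreasing,

$$\chi^2\rho(|z_s|)^2\le\chi^{1/2}\rho(y)^2.$$

If $y\ge4h$, then $\rho(y)\le y\rho(h)/h$, so $\ell\rho(y)^2\le y^2/4\le(y-2h)^2$ and $V_h=0$. Thus

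$$V_h\le\frac{2\rho(h)^2}{h^3}\,\chi^{1/2}\rho(y)^2\,1_{\{0<y<4h\}}.$$

For $h\ge y/4>0$ we have $\rho(h)^2\ge(4h/y)\rho(y/4)^2$, and also $\rho(y)^2\le8\rho(y/4)^2$. Hence

$$\int_0^{h_0}V_h\,\frac{h^2\,dh}{\rho(h)^4}\le2\chi^{1/2}\int_{y/4}^\infty\frac{\rho(y)^2}{h\,\rho(h)^2}\,dh\le16\chi^{1/2}.$$

When $y=0$ the left side is zero. So $R(h)=\mathbb E\int_0^{t_*}\!\int V_h$ satisfies

$$\int_0^{h_0}R(h)\,\frac{h^2\,dh}{\rho(h)^4}\le16\,t_*\int\chi^{1/2}<\infty.$$

By (2), there is a sequence $h_j\to0$ with $R(h_j)\to0$. Along this sequence, Lemma 10, (18) and Fatou's lemma give

$$\mathbb E\|\chi z_{t_*}\|_1\le3\int_0^{t_*}\mathbb E\|\chi z_s\|_1\,ds.$$

This holds for every $t_*$. Gronwall's lemma and continuity give $z\equiv0$ almost surely. ∎
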